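\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cF}{{\cal F}}
\newcommand{\Hm}{H_{\rm meas}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Chow polylogarithms, regulators, and measurable cohomology of motivic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\bf Abstract}. We compute the cohomology of measurable cochains on Bloch's cycle complex of a local field of characteristic zero.

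Over $\C$, with real coefficients, it is one-dimensional in each weight and is spanned by Goncharov's Chow polylogarithm. So every measurable solution of the functional equation of the Chow polylogarithm is a multiple of that function plus a trivial solution. This is a converse to Goncharov's theorem on the Borel class. More generally, for a projective variety with Tate motive his regulator map identifies the measurable cohomology with the dual of the real Deligne cohomology.

With coefficients in $\R/\Z$, and in weights at least two, we get the Pontryagin dual of the integral Deligne cohomology at the infinite places, and of Galois cohomology at the finite ones.

\medskip
{\bf 1. The Chow polylogarithm and the Borel class}.
Let $\square=\PP^1-\{1\}$, and let $X$ be a smooth projective variety over a field. Consider the irreducible subvarieties of codimension $n$ in $X\times\square^m$ which meet properly all intersections of the faces $x_j=0,\infty$. Those pulled back along a projection $\square^m\to\square^{m-1}$ are called degenerate and are set equal to zero. The others form a basis $S_m(X;n)$ of a group $\cZ_m(X;n)$. The alternating sum $\partial$ of the intersections with the faces turns these groups into Bloch's complex, with homology $CH^n(X,m)$. For $X={\rm Spec}(F)$ we write $\cZ_\bullet(F;n)$.

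Goncharov ([G2], [G3]) attaches to rational functions $f_1,\dots,f_m$ the form
$$
r_{m-1}(f_1,\dots,f_m)={\rm Alt}_m\sum_{0\le 2j<m}
\frac{\log|f_1|\ \bigwedge_{a=2}^{2j+1}d\log|f_a|\wedge\bigwedge_{a=2j+2}^{m}i\,d\arg f_a}{(2j+1)!\,(m-2j-1)!}.
$$
The {\it Chow $n$-logarithm} is the following function on $S_{2n-1}(\C;n)$:
$$
\cP_n(Y)=(2\pi i)^{1-n}\int_{Y(\C)}r_{2n-2}(x_1,\dots,x_{2n-1})\in\R(n-1).
$$
It is a solution of the functional equation
\begin{equation}\label{fe}
c(\partial W)=0\qquad\mbox{for all }W\in\cZ_{2n}(\C;n).
\end{equation}
We use cubes because the simplicial formula of [G3] needs a correction at the hyperplane at infinity, see [KLL].

The same integral over $\C\PP^{n-1}$, taken for ratios of linear forms, is the Grassmannian $n$-logarithm. It defines a measurable cocycle of $GL_n(\C)$. By Theorem 1.1 of [G3] the class of this cocycle is a non-zero rational multiple of the Borel class $b_{2n-1}$.

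Later Burgos Gil, Feliu and Takeda [BFT] proved that Goncharov's map on cycle complexes induces Beilinson's regulator. Kerr, Lewis and Lopatto [KLL] gave simplicial formulas with values in $\C/\Q(n)$. Kupers, Rudenko and Sierra [KRS] represented multiples of the Borel classes by multiple polylogarithms. Rojas [Ro] identified the Grassmannian $n$-logarithm with an integral of the Borel form over an ideal simplex.

These results concern particular cocycles. Our goal is to find all of them. For equations indexed by configurations of points, the models are Bloch's characterization of the dilogarithm as the only measurable solution of the five term equation [Bl1], and Goncharov's characterization of the trilogarithm ([G1], Theorem 1.10). Equation (\ref{fe}) involves subvarieties of all degrees, and no Lie group acts on the data in a way that would reduce it to group cohomology. As far as I know, its measurable solutions have not been determined before.

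\medskip
{\bf 2. Measurable cohomology of Bloch's complex}.
Let $X$ be defined over a local field $K$ of characteristic zero. The Chow varieties make $S_m(X;n)$ a standard Borel space. In this paper {\it measurable} means Borel measurable and defined everywhere. For a second countable locally compact abelian group $A$, the measurable functions $S_m(X;n)\to A$ form a complex with differential $c\mapsto c\circ\partial$. We denote its cohomology by $\Hm^m(X,n;A)$, and by $\Hm^m(K,n;A)$ if $X={\rm Spec}(K)$.

\begin{theorem}\label{A}
Let $n\ge1$.

a) One has $\Hm^m(\C,n;\R)=0$ for $m\ne 2n-1$. The space $\Hm^{2n-1}(\C,n;\R)$ is one-dimensional and is spanned by the class of $i^{1-n}\cP_n$.

b) For every $N\ge n$ the motivic Chern class $c_n$ induces an isomorphism of this space onto the line in $\Hm^{2n-1}(GL_N(\C),\R)$ spanned by $b_{2n-1}$.
\end{theorem}

Thus each real measurable solution of (\ref{fe}) can be written as
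$$
c(Y)=\lambda\cdot i^{1-n}\cP_n(Y)+g(\partial Y),
$$
with a unique $\lambda\in\R$ and a measurable $g$. We assume no continuity, growth condition, skew-symmetry or multiplicativity. The second term cannot be dropped, since every $g$ gives a solution.

By b) and Goncharov's theorem, the class which $c$ induces on $GL_n(\C)$ is a multiple of the Grassmannian class. If this multiple is zero, then $c$ is a coboundary on the whole cycle complex. The vanishing for $m\ge 2n$ is a measurable counterpart of the Beilinson--Soul\'e conjecture. It does not imply that conjecture.

\medskip
{\bf 3. The regulator map on motivic complexes}.
Let $X$ be a smooth projective complex variety. Goncharov's regulator map $\cP$ sends $Y\in S_m(X;n)$ to the current
$$
\omega\longmapsto(2\pi i)^{n-m}\int_{Y(\C)}r_{m-1}(x_1,\dots,x_m)\wedge\omega
$$
on $X(\C)$. For $m=0$ the form $r_{m-1}$ is omitted. The same formula gives zero on degenerate cycles, as one sees from the symmetry $x_j\mapsto1/x_j$.

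We use the following result of [BFT]. Up to non-zero normalizing constants, $\cP$ is a morphism from $\cZ_\bullet(X;n)$ to the real Deligne complex of currents, and it induces Beilinson's regulator
$$
CH^n(X,m)\lra H^{2n-m}_{\cal D}(X,\R(n)).
$$

A linear form $\lambda$ on the target is given by pairing with a smooth form $\omega_\lambda$. This form is closed in the dual complex, and is unique up to an exact one. The cocycles $Y\mapsto\langle\cP(Y),\omega_\lambda\rangle$ therefore define a map
\begin{equation}\label{dual}
\cP^*: H^{2n-m}_{\cal D}(X,\R(n))^*\lra\Hm^m(X,n;\R).
\end{equation}

\begin{theorem}\label{B}
Suppose that the rational Chow motive of $X$ is a direct sum of Tate motives. Then (\ref{dual}) is an isomorphism for all $n,m\ge0$.
\end{theorem}

This applies to flag varieties, smooth projective toric varieties and rational surfaces. For such $X$ the homomorphism of complexes constructed by Goncharov loses nothing that real measurable cochains can detect.

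\medskip
{\bf 4. The integral version at all places}.
The introduction to [G3] asks for a target of the regulator map at every place of a number field. Measurable cochains lead to an answer which is defined in the same way at all places. Put $\T=\R/\Z$, and consider the locally compact groups
$$
D^i(K,n)=\begin{cases}
H^{i-1}({\rm Gal}(\C/K),\C/\Z(n)) & \mbox{if }K=\R\mbox{ or }\C,\\[2pt]
\varprojlim_l H^i(K,\mu_l^{\otimes n}) & \mbox{if }[K:\Q_p]<\infty.
\end{cases}
$$

\begin{theorem}\label{C}
Let $K$ be a local field of characteristic zero, $n\ge2$ and $i\le n$. There is a measurable cocycle
$$
\rho: S_{2n-i}(K;n)\lra D^i(K,n)
$$
such that $\chi\mapsto[\chi\circ\rho]$ is an isomorphism from the Pontryagin dual of $D^i(K,n)$ onto $\Hm^{2n-i}(K,n;\T)$. For $K=\C$ and $i=1$ one can take for $\rho$ a lift of $\cP_n$ from $\R(n-1)$ to $\C/\Z(n)$.
\end{theorem}

There are no cycles for $i>n$, so this covers all degrees. The proof gives the existence of $\rho$, not a formula for it.

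{\bf Example}. Let $n=i=2$. Then $CH^2(K,2)=K_2(K)$, and the cocycles are the measurable Steinberg symbols with values in $\T$. The group $D^2(K,2)$ is zero for $K=\C$, and is the group of roots of unity of $K$ otherwise. This case is Moore's theorem [Mo]. So Moore's theorem and the uniqueness of the Chow dilogarithm are the cases $i=2$ and $i=1$ of one statement.

\medskip
{\bf 5. What remains open}.
Theorem \ref{B} needs some hypothesis. If $H^{1,1}(X)$ is not spanned by divisors, then (\ref{dual}) is not injective for $n=1$, $m=0$. With finite coefficients, Suslin [S3] proved that the higher Chow groups of any smooth complex variety agree with its \'etale cohomology in weights $n\ge\dim X$. This suggests the following.

{\bf Problem}. Is (\ref{dual}) an isomorphism for every $X$ when $n\ge\dim X$?

I cannot prove this, even for curves of positive genus.

\medskip
{\bf 6. The method}.
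In Chapter 2 we show that homological constructions which are functorial in the field are automatically measurable. The sheaves on Borel spaces used there are modelled on the condensed abelian groups of Clausen and Scholze [CS]. In Chapter 3 we show that Bloch's complex is a functorial retract of the standard complex of $GL_N$, in a range of degrees and up to one integer denominator. This reduces the problem to the cohomology of locally compact groups. Chapters 4 and 5 contain the proofs of the theorems.

The comparison of the $K$-theory of local fields with its topological version goes back, for finite coefficients, to Suslin [S2]. See [Ao] for a condensed approach.

\section{Functors on fields and measurable cochains}

Fix a local field $K$ of characteristic zero and a countable subfield $k\subset K$. Let ${\rm Fields}_k$ be the category of finitely generated extensions of $k$. Let ${\bf D}$ be the derived category of functors from ${\rm Fields}_k$ to abelian groups. We extend such functors to all extensions of $k$ by filtered colimits.

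We use two facts on standard Borel spaces ([Ke], \S\S15, 18). A measurable bijection has a measurable inverse. A finite-to-one measurable map has Borel image and admits a measurable section over this image.

\medskip
{\bf 1. Sheaves on Borel spaces}.
Let ${\cal B}$ be the category of contravariant functors from standard Borel spaces to abelian groups which turn countable disjoint unions into products. Products of abelian groups are exact. Hence ${\cal B}$ is abelian, and exactness in ${\cal B}$ is checked on each space separately. A second countable locally compact abelian group $A$ gives the object
$$
U\longmapsto\{\mbox{measurable maps }U\to A\}.
$$

Let $S$ be a standard Borel space. A map from $U$ to the free abelian group on $S$ is called measurable if, on each piece of a countable Borel partition of $U$, it has the form $t\mapsto\sum_j n_j[s_j(t)]$. Here the sum is finite, the $n_j$ are fixed integers and the $s_j$ are measurable. These maps form an object $\Z[S]$ of ${\cal B}$. For every ${\cal G}\in{\cal B}$ one has
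$$
\Hom(\Z[S],{\cal G})={\cal G}(S).
$$
Indeed, $g\in{\cal G}(S)$ sends the map above to the section equal to $\sum n_js_j^*g$ on each piece. This is well defined, since we can refine the partition until any two of the maps $s_j$ either coincide or differ at every point.

So $\Z[S]$ is projective. For a homological complex $P$ with terms $\Z[S_m]$, $m\ge0$, the group $\Hom_{D({\cal B})}(P,A[m])$ is therefore the $m$-th cohomology of the complex of measurable functions $S_\bullet\to A$.

\medskip
{\bf 2. The measurable realization}.
A field $E\in{\rm Fields}_k$ is countable. So $\Hom_k(E,K)$, being closed in $K^E$, is a standard Borel space.

A {\it chart} on $U$ consists of a countable partition into non-empty Borel sets $U_\alpha$, fields $E_\alpha\in{\rm Fields}_k$, and measurable maps $U_\alpha\to\Hom_k(E_\alpha,K)$. A second chart refines the first if each of its pieces $U'_\beta$ lies in some $U_\alpha$, and there is an embedding $E_\alpha\to E'_\beta$ compatible with the maps to $K$. Such an embedding is unique.

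Any two charts have a common refinement. Indeed, a point of $U_\alpha\cap U'_\beta$ gives a homomorphism $E_\alpha\otimes_kE'_\beta\to K$. The source is a countable noetherian ring, so it has countably many prime ideals. The set where the kernel equals a given prime is Borel. We take these sets as the new pieces, and the residue fields as the new fields.

For a functor $\cF$ on ${\rm Fields}_k$ put
$$
\cF^\natural(U)=\varinjlim_{\rm charts}\ \prod_\alpha\cF(E_\alpha).
$$
This is an object of ${\cal B}$. Products and directed colimits are exact, so $\cF\mapsto\cF^\natural$ is exact and gives a functor ${\bf D}\to D({\cal B})$. For $\cF\in{\bf D}$ we set
\begin{equation}\label{def}
\Hm^m(\cF;A)=\Hom_{D({\cal B})}(\cF^\natural,A[m]).
\end{equation}
This is an additive contravariant functor on ${\bf D}$. For $m\le M$ it does not change if we replace $\cF$ by its canonical truncation in homological degrees $\le M$.

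\begin{lemma}\label{closed}
Suppose that $\cF\in{\bf D}$ is acyclic on every subfield $L\supset k$ of $K$ which is algebraically closed in $K$. Then $\cF^\natural$ is acyclic.
\end{lemma}

{\bf Proof}. By exactness we may assume that $\cF$ is a single functor. Take $a\in\cF(E)$ and an embedding $\sigma:E\to K$. The element $a$ dies in the algebraic closure of $\sigma(E)$ in $K$. So it dies in a finite extension $E'$ of $E$ to which $\sigma$ extends.

There are countably many finite extensions $E'$ which kill $a$. The maps $\Hom_k(E',K)\to\Hom_k(E,K)$ are finite-to-one, and we have just seen that their images cover the target. Using measurable sections of these maps, we refine any chart carrying a section of $\cF^\natural$ to one on which this section is zero. \eop

{\bf 3. Cycles and matrices}.
Let $X$ be a smooth projective variety over $k$. Denote by $\cZ(X;n)$ the complex of functors $F\mapsto\cZ_\bullet(X_F;n)$. If $X$ is a point we write $\cZ(n)$. Denote by $C(GL_N)$ the reduced standard complex, with terms $F\mapsto\Z[GL_N(F)^m]$, $m\ge1$.

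\begin{proposition}\label{real}
For $\cF=\cZ(X;n)$ the group (\ref{def}) is $\Hm^m(X_K,n;A)$. For $\cF=C(GL_N)$ and $m\ge1$ it is the measurable group cohomology $\Hm^m(GL_N(K),A)$.
\end{proposition}

{\bf Proof}. Put $S=S_m(X_K;n)$ and $\cF_m(F)=\cZ_m(X_F;n)$. We show that $\cF_m^\natural=\Z[S]$.

Let ${\rm Ch}$ be the countable disjoint union of the Chow varieties of effective cycles of codimension $n$ in $X\times(\PP^1)^m$. Since the characteristic is zero, its points over a field are the effective cycles over that field. Addition of cycles is a finite-to-one morphism. So the irreducible cycles form a Borel subset of ${\rm Ch}(K)$.

The other conditions defining $S$ depend only on the underlying scheme point of ${\rm Ch}$, and there are countably many such points. Hence $S$ is Borel as well. Summation is a measurable bijection from finite multisets of irreducible cycles onto ${\rm Ch}(K)$. So the decomposition of a cycle into components is measurable.

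A section of $\cF_m^\natural$ over $U$ defines a map $U\to\cF_m(K)$, which is measurable by the last remark. The section is determined by this map, because base change of cycles is injective.

Conversely, let $s:U\to S$ be measurable. Partition $U$ according to the scheme point $x\in{\rm Ch}$ underlying $s(t)$. On each piece $s$ is a measurable family of embeddings $k(x)\to K$, applied to a fixed cycle over $k(x)$. So $s$ comes from $\cF_m^\natural(U)$. This proves the claim, and shows that $\partial$ is measurable.

The argument for $C(GL_N)$ is the same, with $GL_N^m$ in place of ${\rm Ch}$. It remains to apply Section 2.1. \eop

The cubical complex, Bloch's simplicial complex and $R\Gamma(X_F,\Z(n))[2n]$ are connected by quasi-isomorphisms which commute with extensions of $F$ ([L1]; [MVW], Lectures 16--19). Here $\Z(n)$ is Voevodsky's motivic complex. So they are isomorphic in ${\bf D}$. In particular the simplicial complex has the same measurable cohomology as the cubical one.

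\section{Bloch's complex and the standard complex of $GL_N$}

{\bf 1. The statement}.
Fix integers $N>M\ge1$, and let $\tau$ be the canonical truncation in degrees $\le M$. By Suslin's stability theorem for infinite fields [S1], the inclusion $GL_N\subset GL_{2N}$ induces an isomorphism $\tau C(GL_N)\to\tau C(GL_{2N})$ in ${\bf D}$. So the homomorphism $g\mapsto g\oplus g$ defines an endomorphism $T$ of $\tau C(GL_N)$.

\begin{proposition}\label{retract}
There are an integer $e\ge1$ and morphisms in ${\bf D}$
$$
\bigoplus_{n=1}^M\tau\cZ(n)\stackrel{u}{\lra}\tau C(GL_N)\stackrel{v}{\lra}\bigoplus_{n=1}^M\tau\cZ(n)
$$
such that $vu=e\cdot{\rm id}$ and $Tu=2u$.
\end{proposition}

On rational homology this is the combination of Bloch's theorem ([Bl2], [L1]) with the Milnor--Moore theorem. We need it in the derived category of functors, and for Theorem \ref{C} we need a single denominator $e$.

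We work with functors from ${\rm Fields}_k$ to spectra, or to complexes. A morphism is an {\it isogeny} if it becomes invertible when the $\Hom$ groups of the homotopy category are tensored by $\Q$.

Suppose that an object has finitely many non-zero homotopy functors, and each of them is killed by some positive integer. Then its identity map is torsion, by induction on the Postnikov tower. So a morphism between bounded objects is an isogeny if its kernel and cokernel on each homotopy functor have bounded exponent.

Let $\widetilde K$ be the functor which sends $F$ to the connected cover of the $K$-theory spectrum of $F$.

\medskip
{\bf 2. Splitting the motivic filtration}.
We use the following results on the stable motivic category over $k$. Write $f_q$ for the $q$-effective cover and $H\Z$ for the motivic cohomology spectrum.

i) The $q$-th slice of the $K$-theory spectrum $KGL$ is $\Sigma^{2q,q}H\Z$. For $q\ge0$ and a field $F$, the spectrum $(f_qKGL)(F)$ is the $q$-th term of the homotopy coniveau tower of $K(F)$. In particular it is $(q-1)$-connected ([L2]).

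ii) One has $KGL_\Q=\bigoplus_q\Sigma^{2q,q}H\Q$ ([Ri], [CD]).

iii) One has $H\Z=MGL/(a_1,a_2,\dots)$, where $MGL$ is the algebraic cobordism spectrum and $a_j$ has bidegree $(2j,j)$ (Hopkins--Morel, Hoyois [H]).

\begin{lemma}\label{split}
The functors to spectra $\tau\widetilde K$ and $\bigoplus_{n=1}^M\tau\cZ(n)$ are isogenous.
\end{lemma}

{\bf Proof}. Put
$$
V=f_1KGL/f_{M+1}KGL,\qquad V'=\bigoplus_{n=1}^M\Sigma^{2n,n}H\Z.
$$
Both lie in the right orthogonal ${\cal O}$ of the category of $(M+1)$-effective spectra. That category is generated by compact objects, so ${\cal O}$ is closed under direct sums.

Call a spectrum $E$ {\it small} if $[E,-]$ commutes with direct sums of objects of ${\cal O}$. The small spectra form a triangulated subcategory containing the compact spectra and the $(M+1)$-effective ones.

The spectrum $MGL$ is built from the cells $S^{2j,j}$, $j\ge0$, with finitely many cells for each $j$. So $\Sigma^{2q,q}MGL$ is small for $q\ge0$. Hence so is $\Sigma^{2q,q}MGL/(a_1,\dots,a_M)$. By iii) the cone of the map from this spectrum to $\Sigma^{2q,q}H\Z$ is $(M+1)$-effective. Therefore $V'$ is small, and by i) so is $V$.

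Rationalization is a sequential colimit. It follows that
$$
[E,E']\otimes\Q=[E,E'_\Q]\qquad\mbox{for }E,E'\in\{V,V'\}.
$$
The functors $f_q$ commute with rationalization, so ii) gives $V_\Q\cong V'_\Q$. Thus there are maps $V\to V'\to V$ whose two compositions are equal to a non-zero multiple of the identity.

Now evaluate on fields and truncate. By i) the spectrum $V$ gives $\tau\widetilde K$, while $V'$ gives $\bigoplus\tau\cZ(n)$. \eop

{\bf 3. The primitive part}.
Put $W=\Sigma^\infty\Omega^\infty\widetilde K$. Let $\varepsilon:W\to\widetilde K$ be the counit, and $\iota:\Phi\to W$ its fiber. Multiplication by $2$ on $\widetilde K$ induces endomorphisms of $W$ and $\Phi$, which we again denote by $T$.

\begin{lemma}\label{prim}
After the $\Hom$ groups are tensored by $\Q$, the map $\tau W\to\tau\widetilde K$ has a section $s$ with $Ts=2s$.
\end{lemma}

{\bf Proof}. The Goodwillie tower of $\Sigma^\infty\Omega^\infty$ (see [AK]) gives a natural tower for $\Phi$ with layers
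$$
\Phi_j=(\widetilde K^{\wedge j})_{h\Sigma_j},\qquad j\ge2.
$$
Since $\widetilde K$ is connected, $\pi_q\Phi$ is computed by a finite stage of this tower which depends only on $q$.

The homology of $\Sigma_j$ in positive degrees is killed by $j!$. By the homotopy orbit spectral sequence, $(j!)^q\pi_q\Phi_j$ lies in the image of $\pi_q\widetilde K^{\wedge j}$. On this image $T$ acts by $2^j$, and $2^j\neq2$. So the kernel and cokernel of $T-2$ on $\pi_q\Phi_j$ have bounded exponent. By induction along the tower the same holds on $\pi_q\Phi$. Hence $T-2$ is an isogeny of $\tau\Phi$.

The map $\varepsilon$ is onto on homotopy groups, since $\Omega^\infty\varepsilon$ has a section. So $\tau\Phi\to\tau W\to\tau\widetilde K$ is a fiber sequence. Its connecting map $w$ satisfies $(T-2)w=0$. Thus $w$ vanishes after tensoring by $\Q$, and we get a section $s_0$.

Since $\varepsilon(T-2)s_0=0$, we can write $(T-2)s_0=\iota a$. Put $s=s_0-\iota(T-2)^{-1}a$. \eop

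{\bf Proof of Proposition \ref{retract}}. Apply the additive functor $E\mapsto\tau(\Z\wedge E)$ to Lemmas \ref{split} and \ref{prim}. Here $\Z$ is the ordinary Eilenberg--MacLane spectrum, so this functor takes values in ${\bf D}$.

The stable homotopy groups of spheres are finite in positive degrees. So for a connective complex $E$ the unit $\tau E\to\tau(\Z\wedge E)$ has kernel and cokernel of bounded exponent on homotopy. The same then holds for its left inverse $\tau(\Z\wedge E)\to\tau E$, which is a morphism of complexes. Thus our functor sends $\tau\cZ(n)$ to an object of ${\bf D}$ isogenous to $\tau\cZ(n)$.

It sends $\tau W$ to the truncated reduced chain complex of $\Omega^\infty\widetilde K$. By Quillen's theorem and stability, the natural map $BGL_N(F)\to\Omega^\infty\widetilde K(F)$ identifies this complex with $\tau C(GL_N)$. Addition in $K$-theory is induced by direct sum, so the two meanings of $T$ agree.

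We get morphisms with $vu={\rm id}$ and $Tu=2u$ in ${\bf D}\otimes\Q$. It remains to multiply them by sufficiently divisible integers. \eop

\section{Real coefficients}

{\bf 1. Measurable cohomology of $GL_N$}.
Let $G$ be a second countable locally compact group. We use the following theorems ([W], [AM]). The measurable and continuous cohomology of $G$ with coefficients in $\R$ agree. If $G$ is totally disconnected, they also agree with coefficients in $\Z$. If $G$ is a Lie group, then $\Hm^*(G,\Z)$ is the cohomology of its classifying space.

By the van Est theorem,
\begin{equation}\label{vanest}
\Hm^*(GL_N(\C),\R)=\Lambda^*(b_1,b_3,\dots,b_{2N-1}).
\end{equation}
We normalize the Borel classes to be real. The class $b_{2j-1}$ is given by a multiple of the invariant form ${\rm tr}(h^{-1}dh)^{2j-1}$ on positive Hermitian matrices. It is compatible with restriction to smaller $N$, and vanishes for $N<j$. Its pull-back under $g\mapsto g\oplus g$ is $2b_{2j-1}$.

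\medskip
{\bf 2. Proof of Theorem \ref{A}}.
We first check that the functions $Y\mapsto\langle\cP(Y),\omega\rangle$ are measurable. Consider the cycles lying over one scheme point of ${\rm Ch}$. Up to subsets of measure zero they are fibers of one smooth algebraic family. Our function is an absolutely convergent integral of a measurable form along these fibers, so it is measurable by Fubini's theorem. There are only countably many scheme points.

Beilinson's regulator on $CH^n(\C,2n-1)$ is not zero ([Be], [Bo]). By [BFT] it is induced by a multiple of $\cP_n$. A coboundary vanishes on closed cycles, so
\begin{equation}\label{nonzero}
0\ne[i^{1-n}\cP_n]\in\Hm^{2n-1}(\C,n;\R)\qquad\mbox{for all }n\ge1.
\end{equation}

a) There are no cycles for $m=0$. Let $m\ge1$, and take any $N>M\ge m$. Apply the functor (\ref{def}) to Proposition \ref{retract}. By Proposition \ref{real} we get a surjection
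$$
u^*:\Hm^m(GL_N(\C),\R)\lra\bigoplus_{n=1}^M\Hm^m(\C,n;\R)
$$
which vanishes on the image of $T^*-2$.

The operator $T^*$ acts by $2^j$ on a product of $j$ generators in (\ref{vanest}). So the cokernel of $T^*-2$ is zero for even $m$, and is one-dimensional for odd $m$. For even $m$ all the summands therefore vanish. For odd $m$ the summand with $2n-1=m$ is not zero by (\ref{nonzero}). Hence it is one-dimensional, and the other summands vanish. Since $M$ is arbitrary, this proves a).

b) The universal Chern class $c_n\in H^{2n}(B_\bullet GL_N,\Z(n))$ (see [Pu]) gives a morphism $C(GL_N)\to\cZ(n)$ in ${\bf D}$. It therefore induces a map $c_n^*$ on measurable cohomology, compatible with restriction in $N$. Let $\beta_N$ be the image of the class (\ref{nonzero}).

The Chern class $K_{2n-1}(\C)\to CH^n(\C,2n-1)$ is rationally onto ([Bl2], [L1]). So for large $N$ the class $\beta_N$ takes a non-zero value on a homology class of $GL_N(\C)$. By (\ref{vanest}), restriction from $GL_N$ to $GL_n$ is bijective in degree $2n-1$. Hence $\beta_N\ne0$ for all $N\ge n$.

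The class $c_n$ vanishes on $GL_{n-1}$, and so does $\beta_N$. In degree $2n-1$ the kernel of restriction to $GL_{n-1}$ is spanned by $b_{2n-1}$. This proves b). \eop

{\bf 3. Proof of Theorem \ref{B}}.
Choose a countable field $k\subset\C$ over which $X$ and the decomposition of its motive are defined. Put $h_q=\dim H^{2q}(X(\C),\R)$.

After clearing denominators, the decomposition gives maps in both directions between the integral motive of $X$ and $\bigoplus_q\Z(q)[2q]^{h_q}$. We may assume that both compositions are equal to a non-zero multiple of the identity. Therefore $\cZ(X;n)$ is isogenous in ${\bf D}$ to
$$
\bigoplus_{q\le n}\cZ(n-q)^{h_q},\qquad\mbox{where }\cZ(0)=\Z.
$$
By Theorem \ref{A}, the space $\Hm^m(X,n;\R)$ has dimension $h_n$ for $m=0$ and $h_{n-j}$ for $m=2j-1$. It vanishes for even $m>0$.

The cohomology of $X$ is spanned by algebraic cycles. So $H^{2n}_{\cal D}(X,\R(n))=H^{2n}(X,\R(n))$, and
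$$
H^{2n-2j+1}_{\cal D}(X,\R(n))=H^{2n-2j}(X,\R(n-j))\otimes\C/\R(j),\qquad j\ge1.
$$
The groups $H^{2n-m}_{\cal D}(X,\R(n))$ with even $m>0$ vanish. Thus the two sides of (\ref{dual}) have the same dimension.

Beilinson's regulator is multiplicative, and is not zero on $CH^j(\C,2j-1)$. Taking products with cycles of codimension $n-j$ on $X$, we see that its image spans $H^{2n-m}_{\cal D}(X,\R(n))$ over $\R$. If $\cP^*\lambda=0$, then $\lambda$ vanishes on this image, so $\lambda=0$. Hence (\ref{dual}) is injective, and therefore bijective. \eop

\section{Coefficients in $\R/\Z$}

In this chapter $n\ge2$, and $k$ is the algebraic closure of $\Q$ in $K$. We write $H^m(A)$ for $\Hm^m(K,n;A)$.

Let $C^\bullet$ be the complex of integer valued measurable cochains. It is torsion free, and $C^\bullet/l$ is the complex of measurable cochains with values in $\Z/l$. The map $\R\to\T$ has a measurable section, so there is an exact sequence
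\begin{equation}\label{les}
H^m(\Z)\to H^m(\R)\to H^m(\T)\to H^{m+1}(\Z)\to H^{m+1}(\R).
\end{equation}
Propositions \ref{real} and \ref{retract} give the following.

\medskip
$(*)$ {\it For each $m\ge1$ there are $e,N\ge1$ such that, for every $A$, multiplication by $e$ on $H^m(A)$ factors through $\Hm^m(GL_N(K),A)$.}

\medskip
{\bf 1. Finite coefficients}.

\begin{lemma}\label{finite}
For $i\le n$ one has $H^{2n-i}(\Z/l)=\Hom(H^i(K,\mu_l^{\otimes n}),\Z/l)$. For $i>n$ this group is zero. In particular all the groups $H^m(\Z/l)$ are finite.
\end{lemma}

{\bf Proof}. Let $L\subset K$ be algebraically closed in $K$. Then $L$ and $K$ have the same absolute Galois group. Indeed, $L$ is algebraically closed, or real closed, or henselian with completion $K$.

By the Beilinson--Lichtenbaum theorem of Rost and Voevodsky [V], the homology of $\cZ_\bullet(L;n)/l$ in degree $2n-i$ is $H^i(L,\mu_l^{\otimes n})$ for $i\le n$. It is zero for $i>n$. So the map
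$$
\cZ_\bullet(k;n)/l\lra\cZ_\bullet(L;n)/l
$$
is a quasi-isomorphism.

By Lemma \ref{closed}, the map from the countable discrete complex $\cZ_\bullet(k;n)$ to $\cZ(n)^\natural$ is a quasi-isomorphism modulo $l$ in ${\cal B}$. Thus $l$ acts invertibly on its cone, and there are no non-zero maps from the cone to shifts of $\Z/l$.

It follows that $H^m(\Z/l)$ is computed by arbitrary cochains on $\cZ_\bullet(k;n)$. Since $\Z/l$ is injective over itself, this group is dual to the homology of $\cZ_\bullet(k;n)/l$. Finally, the Galois cohomology of a local field of characteristic zero with finite coefficients is finite. \eop

{\bf 2. The finite places}.

\begin{proposition}\label{padic}
Let $[K:\Q_p]<\infty$. Then $H^m(\R)=0$ for all $m$, and $H^{2n-i}(\T)$ is the Pontryagin dual of $D^i(K,n)$ for $i\le n$.
\end{proposition}

{\bf Proof}. Let $G^0\subset GL_N(K)$ be the subgroup of matrices whose determinant is a unit. It acts on the contractible Bruhat--Tits building with compact open stabilizers, and a simplex is a strict fundamental domain.

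In positive degrees the continuous cohomology of a profinite group is zero with coefficients in $\R$, and is torsion with coefficients in $\Z$. The spectral sequence of the action gives the same statements for $G^0$. Since $GL_N(K)/G^0=\Z$, they hold for $GL_N(K)$ in degrees $\ge2$.

There are no cycles in degrees $m<n$, and $n\ge2$. So $(*)$ shows that $H^m(\R)=0$ and that $H^m(\Z)$ is torsion, for all $m$. Thus $C^\bullet\otimes\Q$ is acyclic, and (\ref{les}) gives
$$
H^m(\T)=H^{m+1}(\Z)=H^m(C^\bullet\otimes\Q/\Z)=\varinjlim_lH^m(\Z/l).
$$
By Lemma \ref{finite}, for $m=2n-i$ this is the dual of the profinite group $D^i(K,n)$. \eop

{\bf 3. The infinite places}.
Let $K=\R$ or $\C$, and put $\Gamma={\rm Gal}(\C/K)$. In this section $\Z(n)=(2\pi i)^n\Z$. The decomposition $\C/\Z(n)=\R(n-1)\oplus\R(n)/\Z(n)$ gives
$$
D^i(K,n)=V^i\oplus B^i,\qquad B^i=H^{i-1}(\Gamma,\R(n)/\Z(n)).
$$
Here $B^i$ is compact, $V^1=\R(n-1)^\Gamma$, and $V^i=0$ for $i\ne1$.

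\begin{proposition}\label{arch}
For $i\le n$ the group $H^{2n-i}(\T)$ is the direct sum of the dual of $V^i$, embedded by $\chi\mapsto[\chi\circ\cP_n]$, and a group isomorphic to the dual of $B^i$.
\end{proposition}

{\bf Proof}. We first show that $H^{2n-i}(\R)$ is the dual space of $V^i$. For $K=\C$ this is Theorem \ref{A}.

For $K=\R$, base change and the norm $Y\mapsto Y+\overline Y$ are measurable chain maps. They identify $H^m(\R)$ with the part of $\Hm^m(\C,n;\R)$ which is invariant under conjugation. Conjugation preserves the form $r_{2n-2}$ and multiplies the orientation of $Y(\C)$ by $(-1)^{n-1}$. So $\cP_n(\overline Y)=(-1)^{n-1}\cP_n(Y)$, and the claim follows.

The integral cohomology groups of the classifying space of $GL_N(K)$ are finitely generated. By $(*)$ the group $eH^m(\Z)$ is finitely generated. The kernel of $e$ on $H^m(\Z)$ is a quotient of $H^{m-1}(\Z/e)$, which is finite. So $H^m(\Z)$ is finitely generated.

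A complex whose cohomology groups $H^m$ are finitely generated, and vanish for $m\ll0$, is determined up to quasi-isomorphism by the orders of its cohomology groups modulo all $l$. Indeed, these orders are $|H^m/l|\cdot|H^{m+1}[l]|$. Large primes $l$ give the ranks. The numbers $|H^m[l]|$, and with them the torsion subgroups, are then found by induction on $m$.

Put $R=\tau^{\le n}R\Gamma(\Gamma,\Z(n))$. Since $H^{n+1}(\Gamma,\Z(n))=0$, the cohomology of $R$ modulo $l$ is $H^i(K,\mu_l^{\otimes n})$ for $i\le n$, and is zero for $i>n$. By Lemma \ref{finite} and the previous paragraph, $C^\bullet$ has the same cohomology as $R\Hom(R[2n],\Z)$.

In particular $H^m(\Z)$ is finite for $m\ne2n$. As $H^{2n}(\R)=0$, all the maps $H^m(\Z)\to H^m(\R)$ vanish. For $i\le n$ we get
$$
H^{2n-i+1}(\Z)\cong\Hom\bigl(H^{i-1}(\Gamma,\Z(n)),\Z\bigr)\oplus{\rm Ext}\bigl(H^i(\Gamma,\Z(n)),\Z\bigr).
$$
This is the dual of $B^i$, because $B^i$ is an extension of the torsion subgroup of $H^i(\Gamma,\Z(n))$ by the torus $H^{i-1}(\Gamma,\Z(n))\otimes\T$.

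Now (\ref{les}) becomes a short exact sequence. It splits, since $H^{2n-i}(\R)$ is divisible. \eop

{\bf 4. Proof of Theorem \ref{C}}.
At a finite place put $V^i=0$ and $B^i=D^i(K,n)$. In all cases $B^i$ is compact, and its dual $\widehat{B^i}$ is countable. Propositions \ref{padic} and \ref{arch} give an embedding $\widehat{B^i}\to H^{2n-i}(\T)$ onto a complement of the dual of $V^i$.

The group of measurable $\T$-valued cochains is divisible, and hence so is the group of coboundaries. Therefore our embedding lifts to a homomorphism $\chi\mapsto c_\chi$ from $\widehat{B^i}$ to the group of cocycles.

For each cycle $Y$ the map $\chi\mapsto c_\chi(Y)$ is a character of $\widehat{B^i}$, that is, a point $\theta(Y)\in B^i$. The function $\theta$ is a cocycle. It is measurable because $\widehat{B^i}$ is countable. We put $\rho=(\cP_n,\theta)$ if $V^i\ne0$, and $\rho=\theta$ otherwise. By construction $\chi\mapsto[\chi\circ\rho]$ is an isomorphism. \eop

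\begin{thebibliography}{MVW}

\bibitem[AK]{AK} S. Ahearn, N. Kuhn, {\it Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. 2 (2002).

\bibitem[Ao]{Ao} K. Aoki, {\it (Semi)topological $K$-theory via solidification}, preprint, 2024.

\bibitem[AM]{AM} T. Austin, C. C. Moore, {\it Continuity properties of measurable group cohomology}, Math. Ann. 356 (2013).

\bibitem[Be]{Be} A. Beilinson, {\it Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).

\bibitem[Bl1]{Bl1} S. Bloch, {\it Higher regulators, algebraic $K$-theory, and zeta functions of elliptic curves}, CRM Monograph Series 11, 2000.

\bibitem[Bl2]{Bl2} S. Bloch, {\it Algebraic cycles and higher $K$-theory}, Adv. Math. 61 (1986).

\bibitem[Bo]{Bo} A. Borel, {\it Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem[BFT]{BFT} J. I. Burgos Gil, E. Feliu, Y. Takeda, {\it On Goncharov's regulator and higher arithmetic Chow groups}, Int. Math. Res. Not. (2011).

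\bibitem[CD]{CD} D.-C. Cisinski, F. D\'eglise, {\it Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[CS]{CS} P. Scholze (joint work with D. Clausen), {\it Lectures on condensed mathematics}, Bonn, 2019.

\bibitem[G1]{G1} A. B. Goncharov, {\it Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).

\bibitem[G2]{G2} A. B. Goncharov, {\it Chow polylogarithms and regulators}, Math. Res. Lett. 2 (1995).

\bibitem[G3]{G3} A. B. Goncharov, {\it Polylogarithms, regulators, and Arakelov motivic complexes}, J. Amer. Math. Soc. 18 (2005); arXiv:math/0207036.

\bibitem[H]{H} M. Hoyois, {\it From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. 702 (2015).

\bibitem[Ke]{Ke} A. Kechris, {\it Classical descriptive set theory}, Springer, 1995.

\bibitem[KLL]{KLL} M. Kerr, J. Lewis, P. Lopatto, {\it Simplicial Abel--Jacobi maps and reciprocity laws}, with an appendix by J. I. Burgos Gil, arXiv:1502.05459.

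\bibitem[KRS]{KRS} A. Kupers, D. Rudenko, I. Sierra, {\it Mixed Tate motives over number fields}, arXiv:2608.26392.

\bibitem[L1]{L1} M. Levine, {\it Bloch's higher Chow groups revisited}, Ast\'erisque 226 (1994).

\bibitem[L2]{L2} M. Levine, {\it The homotopy coniveau tower}, J. Topol. 1 (2008).

\bibitem[MVW]{MVW} C. Mazza, V. Voevodsky, C. Weibel, {\it Lecture notes on motivic cohomology}, Clay Math. Monographs 2, 2006.

\bibitem[Mo]{Mo} C. C. Moore, {\it Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).

\bibitem[Pu]{Pu} O. Pushin, {\it Higher Chern classes and Steenrod operations in motivic cohomology}, $K$-Theory 31 (2004).

\bibitem[Ri]{Ri} J. Riou, {\it Algebraic $K$-theory, ${\mathbb A}^1$-homotopy and Riemann--Roch theorems}, J. Topol. 3 (2010); arXiv:0907.2710.

\bibitem[Ro]{Ro} J. D. Rojas, {\it On explicit formulas for Grassmannian polylogarithms and Gelfand--MacPherson forms}, arXiv:2610.35754.

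\bibitem[S1]{S1} A. Suslin, {\it Homology of $GL_n$, characteristic classes and Milnor $K$-theory}, Lecture Notes in Math. 1046 (1984).

\bibitem[S2]{S2} A. Suslin, {\it On the $K$-theory of local fields}, J. Pure Appl. Algebra 34 (1984).

\bibitem[S3]{S3} A. Suslin, {\it Higher Chow groups and \'etale cohomology}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Studies 143 (2000).

\bibitem[V]{V} V. Voevodsky, {\it On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem[W]{W} D. Wigner, {\it Algebraic cohomology of topological groups}, Trans. Amer. Math. Soc. 178 (1973).

\end{thebibliography}

\end{document}
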